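\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repA}{Theorem~\ref{thmtft}}
\newtheorem*{repB}{Theorem~\ref{thmtorus}}
\newtheorem*{repC}{Theorem~\ref{thmtwist} and Corollary~\ref{corexp}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\normalfont(\arabic*)},itemsep=1pt,topsep=3pt}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
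\newcommand{\Dk}{\mathcal{D}(k)}
\newcommand{\Bord}{\mathsf{Bord}}
\newcommand{\Mark}{\mathsf{Mark}}
\newcommand{\Mor}{\mathsf{Mor}}
\newcommand{\Cob}{\mathsf{Cob}}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\hW}{\widehat{W}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}

\title{\bfseries The Hochschild Complex of a Modular Category\\ and Derived Topological Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Schweigert and Woike showed that $\SL(2,\Z)$ acts projectively, up to coherent homotopy, on the Hochschild complex of a not necessarily semisimple modular category. We prove that this complex is the torus value of a once-extended three-dimensional topological field theory. The theory is defined on the $(\infty,2)$-category of unmarked non-compact bordisms, and it extends to all bordisms exactly when the category is semisimple. A theory of this kind was conjectured by Negron. In particular, the full diffeomorphism group of the torus acts on the Hochschild complex, with one circle of rotations acting through Connes' cyclic symmetry. We deduce that in characteristic zero the twist of a non-semisimple modular category has infinite order, and that a finite-dimensional Hopf algebra of finite exponent is semisimple. The latter answers a question of Etingof and Gelaki.
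\end{abstract}

\tableofcontents

\section{Introduction and outlook}
Let $\cC$ be a \emph{modular category}, that is, a finite ribbon category with non-degenerate braiding. We do not require $\cC$ to be semisimple. The main result of Schweigert and Woike \cite[Theorem~4.7]{SW19} is a homotopy coherent projective action of $\SL(2,\Z)$ on the Hochschild complex
\[ CH(\cC)=\int_{\mathbb{L}}^{X\in\Proj\cC}\cC(X,X)\ . \]
For semisimple $\cC$, this action is a small part of the Reshetikhin--Turaev field theory, which is defined on manifolds of dimension one, two and three. The purpose of this article is to construct the corresponding theory at the chain level for every modular category.

The result of \cite{SW19} has since been developed in three directions.
\begin{enumerate}
\item Surfaces: Mapping class groups of all genera act projectively on derived conformal blocks, on cohomology by \cite{LMSS20} and coherently on chains by \cite{SW21}. These constructions do not involve the identity components of the diffeomorphism groups.
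\item Diffeomorphisms: M\"uller and Woike \cite{MW22} extend Connes' circle action on $CH(\cC)$ to the diffeomorphism group of the solid torus. This group does not contain the $S$-transformation.
\item Three-manifolds: De~Renzi, Gainutdinov, Geer, Patureau-Mirand and Runkel \cite{DGGPR22} construct a field theory $V$ with values in vector spaces; for extensions to the circle see \cite{DeR21,HR24,DeR26}. Building on \cite{CN25}, Negron \cite{Neg26} derives $V$ on an $\infty$-category of bordisms in which every component of every surface carries a marked point. He removes the markings after passing to the homotopy category. He conjectures that they can be removed at the $\infty$-categorical level, and that the theory extends to the circle \cite[Sections~1.3 and~1.6]{Neg26}.
\end{enumerate}

We construct a theory with both of these properties. Let $\Bord$ be the symmetric monoidal $(\infty,2)$-category of closed one-manifolds, surfaces and three-dimensional bordisms with corners, whose higher morphisms are diffeomorphisms and their isotopies. We include the usual anomaly data. We also require bordisms to be \emph{non-compact}, meaning that every component meets the incoming surface. Let $\Mor$ be the Morita $(\infty,2)$-category of differential graded algebras, bimodules and bimodule maps. We write $\F=\int^{X\in\cC}X\otimes X^\vee$ for the canonical coend and $I$ for the unit of $\cC$.

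\begin{repA}
Every modular category $\cC$ gives rise to a symmetric monoidal functor of $(\infty,2)$-categories $\cZ:\Bord\to\Mor$. It sends the circle to the endomorphism algebra of a projective generator of $\cC$ and the closed surface of genus $g$ to $\RHom_\cC(\F^{\otimes g},I)^*$. On closed surfaces and bordisms between them, $H_0\cZ$ is the field theory $V$.
\end{repA}

The restriction on bordisms cannot be dropped. If $\cC$ is not semisimple, then $\cZ$ does not even extend to the three-ball $\emptyset\to\Sp^2$, whereas for semisimple $\cC$ it extends to all bordisms (Proposition~\ref{propsharp}). On the torus we obtain the following strengthening of \cite[Theorem~4.7]{SW19}.

\begin{repB}
The Hochschild complex of a modular category is equivalent to $\cZ(\T^2)$. It therefore carries a homotopy coherent projective action of the topological group $\Diff(\T^2)\simeq\T^2\rtimes\SL(2,\Z)$. The first circle factor acts through Connes' cyclic symmetry, and the induced action of the braid group $B_3$ comes from Lyubashenko's action on the canonical coend.
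\end{repB}

The $S$-transformation exchanges the two circles of rotations. The first is governed by the linear category $\cC$, the second by the ribbon twist. Their being conjugate has purely algebraic consequences.

\begin{repC}
In characteristic zero, a modular category whose twist has finite order is semisimple, and so is a finite-dimensional Hopf algebra of finite exponent.
\end{repC}

The statement on Hopf algebras answers Question~5.3~(1) of Etingof and Gelaki \cite{EG99}, who treated Hopf algebras containing a non-trivial skew-primitive element.

The proof of Theorem~\ref{thmtft} starts from the idea, present in various forms in \cite{LMSS20,SW21,CN25,Neg26}, of labeling auxiliary points by a resolution of the unit. We join these points by arcs through an entire array of composable bordisms at once. The only morphisms that we allow between such systems of arcs are deletions, and $V$ sends these to quasi-isomorphisms. Since arcs in a three-manifold are generically disjoint, the systems form a contractible space, by a type of argument familiar from Galatius and Randal-Williams \cite{GRW14}. All higher coherences result from this contractibility. Gluing along circles is implemented by one-handles, as in Hofer and Runkel \cite{HR24}.

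Some questions are left open. We do not extend $\cZ$ to points, and we do not address the question of Etingof and Gelaki in positive characteristic. We also do not compare our coherence data with the explicit ones of \cite{SW19,SW21,MW22}. For the precise relation to \cite{Neg26}, see Remark~\ref{remnegron}.

\subparagraph{Conventions.} The field $k$ is algebraically closed, and of arbitrary characteristic outside Section~\ref{sectwist}. Manifolds are oriented and diffeomorphisms preserve orientations. We write $\Dk$ for the derived $\infty$-category of $k$. A homotopy coherent action of a topological group $K$ is a functor $BK\to\Dk$. Simplicial objects are tensored degreewise, so that realization is a symmetric monoidal functor from simplicial vector spaces to $\Dk$.

We fix a modular category $\cC$ with twist $\theta$, a projective generator $G$ with endomorphism algebra $A$, and a simplicial projective resolution $\varepsilon:Q_\bullet\to I$. By the Agreement Principle \cite[Section~2.2]{SW19}, the inclusion of $G$ into $\Proj\cC$ identifies the Hochschild complex of $A$ with $CH(\cC)$. This identification respects the cyclic structures.

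\section{Resolved state spaces and excision}\label{secprelim}
This section collects what we need about the underived field theory and proves two homological statements about it.

\subsection{The underived field theory}
Let $\Cob$ be the ordinary category of closed surfaces $\Sigma$ with a Lagrangian $\lambda\subset H_1(\Sigma;\R)$, and of bordisms $M$ with an integer \emph{weight} $w$ \cite[Chapter~IV]{Tur10}. Lagrangians can be pushed forward and pulled back along bordisms, functorially. The composite of $(M,w):(\Sigma,\lambda)\to(\Sigma',\lambda')$ and $(M',w'):(\Sigma',\lambda')\to(\Sigma'',\lambda'')$ has weight
\begin{equation}\label{eqmaslov}
w+w'-\mu(M_*\lambda,\lambda',M'^*\lambda'')\ .
\end{equation}
The Maslov index $\mu$ vanishes if two of its arguments agree.

In the category $\Cob_\cC$, surfaces also carry framed points labeled by objects of $\cC$, and bordisms carry $\cC$-labeled ribbon graphs. A negatively oriented point with label $X$ counts as a point with label $X^\vee$. Morphisms must be \emph{admissible}: a component that misses the incoming boundary has to contain an edge with projective label. By \cite[Theorem~4.12]{DGGPR22} there is a symmetric monoidal functor $V$ from $\Cob_\cC$ to finite-dimensional vector spaces. Put $N(X)=\cC(X,I)^*$. We use the following properties from \cite[Section~4]{DGGPR22}.
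\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} Changing the weight by one multiplies the value of $V$ by a fixed non-zero scalar. The part of a graph inside a ball may be replaced by any linear combination of graphs with the same Reshetikhin--Turaev evaluation, provided that the remainder is admissible.
\item\label{V2} If $\Sigma$ is connected of genus $g$ with labels $X_1,\dots,X_r$, then
\[ V(\Sigma)\cong N(\F^{\otimes g}\otimes X_1\otimes\dots\otimes X_r)\ . \]
This is natural in the labels, where morphisms act by cylinders with coupons. (The isomorphism attaches the points to one coupon in a handlebody, so naturality follows from \ref{V1}.) Points labeled by $I$ may be erased.
\item\label{V3} If $\Sigma$ and $M:\emptyset\to\Sigma$ are connected, then the admissible ribbon graphs in $M$ span $V(\Sigma)$. This is Proposition~4.11 of \cite{DGGPR22} combined with the red-to-blue operation.
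\end{enumerate}
We also use the modified trace $\mathsf{t}$ on $\Proj\cC$, see \cite[Section~2.1]{DGGPR23}. It is cyclic, satisfies $\mathsf{t}(\id_X\otimes f)=\dim(X)\,\mathsf{t}(f)$, and induces natural isomorphisms $\cC(X,P)^*\cong\cC(P,X)$ for projective $P$.

Suppose that $\Sigma$ has two distinguished points labeled by $G$ and $G^\vee$. Attach a one-handle $\D^2\times[-1,1]$ at these points to the top of the cylinder over $\Sigma$, and join the two points by a $G$-labeled strand along its core. We call the result a \emph{handle bordism} $H:\Sigma\to\Sigma'$.

Sending $f\in A$ to a ball containing an unknotted $G$-labeled arc with coupon $f$ defines a map
\begin{equation}\label{eqsphere}
A\longrightarrow V(\Sp^2;G,G^\vee)\ .
\end{equation}
It is surjective by \ref{V1} and \ref{V3}, and hence bijective by \ref{V2}. Attaching this ball to a surface by a one-handle amounts to inserting the coupon $f$. In particular, the handle bordism between two such spheres induces the multiplication of $A$.

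\subsection{Deletion and excision}
Let $T$ be a finite set of additional framed points on $\Sigma\in\Cob_\cC$. Labeling all of them by $Q_p$ in degree $p$ gives a simplicial vector space $V(\Sigma;T)$. For $T\supseteq T'$ there is a \emph{deletion map} $V(\Sigma;T)\to V(\Sigma;T')$. It is given by the cylinder in which the strands starting in $T\setminus T'$ end in a coupon $\varepsilon$.

\begin{lemma}\label{lemdeletion}
Deletion induces an isomorphism on $H_0$. It is an equivalence if every component of $\Sigma$ contains a point of $T'$ or a point with projective label. If $\Sigma$ is connected of genus $g$ without labels and $T\neq\emptyset$, then $V(\Sigma;T)\simeq\RHom_\cC(\F^{\otimes g},I)^*$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is connected. Let $Y$ be the tensor product of $\F^{\otimes g}$ and the labels of $\Sigma$. Then $V(\Sigma;T)\cong N(Y\otimes Q_\bullet^{\otimes T})$ by \ref{V2}. The tensor product is exact, so $Y\otimes Q_\bullet^{\otimes T}$ is a resolution of $Y$ by the Eilenberg--Zilber Theorem. Since $N$ is right exact, the first claim follows. The resolution is projective if $Y$ is projective or $T\neq\emptyset$, which gives the last claim. Under the hypothesis of the second claim, deletion comes from a map of projective resolutions over $\id_Y$. Such a map is a chain homotopy equivalence and is therefore preserved by $N$.
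\end{proof}

The next statement is a derived form of the gluing property of Lyubashenko's modular functor. Closely related results are in \cite{SW21,HR24}. We include a proof because we need it for the specific map $V(H)$.

\begin{proposition}\label{propexcision}
Let $H:\Sigma\to\Sigma'$ be a handle bordism. Assume that the component of $\Sigma'$ containing the new tube has a point with projective label. Then $V(H)$ induces an equivalence from the Hochschild complex $CH(A;V(\Sigma))$ to $V(\Sigma')$.
\end{proposition}

\begin{proof}
We may assume that $\Sigma'$ is connected. Coupons slide through the handle, so $V(H)$ factors through $HH_0(A;V(\Sigma))$.

We first show that $V(H)$ is surjective. Fill each component of $\Sigma$ with a connected three-manifold and attach $H$. By \ref{V3}, the admissible graphs in the resulting manifold span $V(\Sigma')$. Given such a graph, push a projective edge through the cocore of the handle, and fuse all strands meeting the cocore into a single one. Its label $P$ is projective, so $\id_P$ is a sum of morphisms factoring through $G$. By \ref{V1} our vector is a sum of graphs that meet the handle only in its $G$-labeled core. These lie in the image of $V(H)$.

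It remains to prove that $HH_*(A;V(\Sigma))$ is concentrated in degree zero and has the dimension of $V(\Sigma')$.

Suppose that $\Sigma$ is connected. By \ref{V2} we have $V(\Sigma)\cong N(Y\otimes G\otimes G^\vee)$ and $V(\Sigma')\cong N(Y\otimes\F)$, with $Y$ projective. The Hochschild complex of $A$ with coefficients in $G\otimes G^\vee$ is a resolution of $\F$ in $\cC$ \cite[Proposition~3.6]{SW19}. The functor $N(Y\otimes-)\cong\cC(-,Y^\vee)^*$ is exact because $Y^\vee$ is injective. Applying it to this resolution gives the claim.

Suppose that $\Sigma$ has two components. Then $V(\Sigma)\cong N(Y_1\otimes G)\otimes N(G^\vee\otimes Y_2)$ and $V(\Sigma')\cong N(Y_1\otimes Y_2)$, with $Y_1$ or $Y_2$ projective. Since $G^\vee$ is also a projective generator, we may assume by symmetry that $Y_2$ is projective. Then $N(G^\vee\otimes Y_2)\cong\cC(Y_2,G)^*\cong\cC(G,Y_2)$ is a projective right $A$-module. Hence the higher homology vanishes, and the zeroth homology is $\cC(G,Y_2)\otimes_AN(Y_1\otimes G)$. The natural map from this space to $N(Y_1\otimes Y_2)$ is bijective for $Y_2=G$, and so for all projective $Y_2$.
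\end{proof}

\section{The derived field theory}\label{sectft}
We describe the source and target of $\cZ$ as two-fold Segal spaces in Section~\ref{secmodels}. We then show that auxiliary arcs form a contractible choice (Section~\ref{secmarkings}) and construct $\cZ$ (Section~\ref{secconstruction}).

\subsection{Bordisms and bimodules}\label{secmodels}
An \emph{$(m,n)$-grid} consists of a three-dimensional submanifold $W\subset\R^2\times\R^\infty$ without boundary whose projection $p=(p_1,p_2):W\to\R^2$ is proper, and of numbers $s_0\le\dots\le s_m$ and $t_0\le\dots\le t_n$. We require that $p$ is a submersion along the \emph{walls} $p_1^{-1}(s_i)$ and that $p_2$ is a submersion along the \emph{levels} $p_2^{-1}(t_a)$. For each $i$, the components of the $i$-th wall are equipped with oriented parametrizations by $\Sp^1\times\R$ over $\R$. For $i\le j$ and $a\le b$ put
\[ \Sigma^a_{ij}=p^{-1}([s_i,s_j]\times\{t_a\})\ ,\qquad W^{ab}_{ij}=p^{-1}([s_i,s_j]\times[t_a,t_b])\ . \]
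We impose the \emph{non-compactness condition} that every component of $W^{ab}_{ij}$ meets $\Sigma^a_{ij}$.

Gluing disks to $\Sigma^a_{ij}$ along the $i$-th and the $j$-th wall gives a closed surface $\hS^a_{ij}$. If $s_i=s_j$, each circle receives two disks and becomes a sphere. We label the centers of the disks by $G^\vee$ on the $i$-th wall and by $G$ on the $j$-th wall. Gluing in copies of $\D^2\times[t_a,t_b]$ with labeled cores gives a bordism $\hW^{ab}_{ij}:\hS^a_{ij}\to\hS^b_{ij}$, understood as a cylinder if $t_a=t_b$. We also have bordisms
\[ H^a_{ijl}:\hS^a_{ij}\sqcup\hS^a_{jl}\longrightarrow\hS^a_{il}\ ,\qquad B^a_i:\emptyset\longrightarrow\hS^a_{ii}\ . \]
The first has one handle for each circle of the $j$-th wall. The second consists of balls with unknotted $G$-labeled arcs. As bordisms with ribbon graphs, they satisfy the following relations.
\begin{enumerate}[label=(R\arabic*)]
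\item\label{R1} $\hW^{aa}_{ij}=\id$ and $\hW^{bc}_{ij}\circ\hW^{ab}_{ij}=\hW^{ac}_{ij}$.
\item\label{R2} The multiplications $H^a_{ijl}$ are associative with units $B^a_i$.
\item\label{R3} $\hW^{ab}_{il}\circ H^a_{ijl}=H^b_{ijl}\circ(\hW^{ab}_{ij}\sqcup\hW^{ab}_{jl})$ and $\hW^{ab}_{ii}\circ B^a_i=B^b_i$.
\end{enumerate}
Relation \ref{R1} is clear. Relation \ref{R2} holds because handles attached at different places commute, and because a ball cancels a one-handle. In the first equation of \ref{R3}, both sides arise from $W^{ab}_{ij}$ and $W^{ab}_{jl}$, capped along the outer walls, by inserting one copy of $\D^2\times[-1,1]$ with labeled core for each circle of the $j$-th wall. The two pieces are attached along $\Sp^1\times[-1,-\frac12]$ and $\Sp^1\times[\frac12,1]$, and the disks $\D^2\times\{\pm1\}$ are incoming. The second equation holds because $\hW^{ab}_{ii}$ is a product.

An \emph{anomaly datum} on a grid consists of Lagrangians $\lambda^a_{ij}$ for the $\hS^a_{ij}$ and weights $w^{ab}_{ij}$ for the $\hW^{ab}_{ij}$. We require that $(H^a_{ijl})_*(\lambda^a_{ij}\oplus\lambda^a_{jl})=\lambda^a_{il}$, and that \ref{R1}--\ref{R3} hold in $\Cob$ when all $H^a_{ijl}$ and $B^a_i$ have weight zero. This is the customary choice of a Lagrangian for each surface and an integer for each three-manifold:

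\begin{lemma}\label{lemanomaly}
Every choice of the Lagrangians $\lambda^a_{j-1,j}$ and the weights $w^{a-1,a}_{j-1,j}$ extends uniquely to an anomaly datum.
\end{lemma}

\begin{proof}
Necessarily $\lambda^a_{ii}=0$ and $w^{ab}_{ii}=0$, and the relations involving only the spheres $\hS^a_{ii}$ then hold. For $i<l$, let $H^a_{[i,l]}:\bigsqcup_{i<j\le l}\hS^a_{j-1,j}\to\hS^a_{il}$ be the iterated multiplication. We must define $\lambda^a_{il}$ by pushing forward along it, and the condition on Lagrangians follows by functoriality. In each composite occurring in \ref{R2}, the middle Lagrangian is the pushforward of the first. So the Maslov term in \eqref{eqmaslov} vanishes, and \ref{R2} holds.

The weights $w^{ab}_{j-1,j}$ are determined by \ref{R1}. The remaining ones are determined by
\begin{equation}\label{eqweights}
\hW^{ab}_{il}\circ H^a_{[i,l]}=H^b_{[i,l]}\circ\bigsqcup\nolimits_{i<j\le l}\hW^{ab}_{j-1,j}\ .
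\end{equation}
By \eqref{eqmaslov}, two weights on the same bordism agree once they agree after precomposition with some morphism. After precomposition with iterated multiplications, \ref{R1} and the case $i<j<l$ of \ref{R3} follow from \eqref{eqweights}. For $i=j$ or $j=l$, precomposition with the unit turns both sides of \ref{R3} into $\hW^{ab}_{il}$.
\end{proof}

Spaces of grids are defined through smooth families over cartesian spaces $U\cong\R^d$. In such a family, $W\subset U\times\R^2\times\R^\infty$ is submersive over $U$ and proper over $U\times\R^2$, and the other data vary smoothly. By properness and the submersion conditions, the capped surfaces and bordisms at nearby parameters are identified, canonically up to isotopy. If two coinciding walls or levels move apart, the piece between them is a collar, which these identifications absorb. Anomaly data are required to be locally constant.

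For a simplicial presheaf $\mathcal{P}$ on cartesian spaces, let $|\mathcal{P}|$ be the realization of $[q]\mapsto\mathcal{P}(\Delta^q_e)$, where $\Delta^q_e\cong\R^q$ is the extended simplex. We need the following standard fact, see \cite{Bun22}, \cite[Proposition~13.9]{Pav22} and \cite[Proposition~5.1.1]{GP20}.
\begin{enumerate}[label=(S)]
\item\label{S} If $\mathcal{P}\to\mathcal{P}'$ is a weak equivalence on the stalks at $0\in\R^d$ for all $d$, then $|\mathcal{P}|\to|\mathcal{P}'|$ is a weak equivalence.
\end{enumerate}

Let $\Bord^r_{m,n}(U)$ be the set of families of $r$ disjoint $(m,n)$-grids with common $s_i$ and $t_a$, each with an anomaly datum. This is bisimplicial in $(m,n)$ by reindexing walls and levels. It is functorial in the pointed set $\{*,1,\dots,r\}$ by taking unions and discarding the grids sent to $*$.

Without parametrizations, anomaly data and the non-compactness condition, the spaces $|\Bord^r_{m,n}|$ form the standard symmetric monoidal two-fold Segal space of bordisms, see \cite[Section~2.2]{Lur09} and \cite{CS19}. The three modifications preserve the Segal conditions. Parametrizations are a choice of representatives for the objects, and forgetting them is fully faithful and essentially surjective. Anomaly data are covered by Lemma~\ref{lemanomaly}. Non-compact bordisms are closed under both compositions and under disjoint union. The completion of $|\Bord^\bullet_{\bullet,\bullet}|$ is the $(\infty,2)$-category $\Bord$.

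For the target we use Haugseng's Morita category of $\Dk$ \cite[Section~4]{Hau17}. A string of $m$ bimodules is encoded by objects $M_{ij}\in\Dk$ for $0\le i\le j\le m$, with coherently associative and unital multiplications $M_{ij}\otimes M_{jl}\to M_{il}$. The string is called \emph{composite} if all the induced maps
\begin{equation}\label{eqcomposite}
M_{ij}\otimes^{\mathbb{L}}_{M_{jj}}M_{jl}\longrightarrow M_{il}
\end{equation}
are equivalences. Let $\Mor_{m,n}$ be the space of chains of $n$ maps of composite strings that are equivalences on the algebras $M_{ii}$. This is a two-fold Segal space, symmetric monoidal under the entrywise tensor product, and $\Mor$ is its completion. The endomorphisms of the unit of $\Mor$ form $\Dk$.

\subsection{Markings}\label{secmarkings}
\begin{definition}
A \emph{strand} in a grid is an embedding $[0,1]\to W$ with a nowhere vanishing normal vector field, subject to the following conditions. It misses the walls, it starts below the level $t_0$, and its end lies on no level. It meets each level at most once, and it does so transversally and upwards.

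A \emph{marking} is a finite set of disjoint strands such that, for each $a$, every closed component of $\Sigma^a_{0m}$ meets a strand. A marking of a family is a finite set of smooth families of strands which is a marking in each fiber.
\end{definition}

Let $\Mark^r_{m,n}(U)$ be the poset of elements of $\Bord^r_{m,n}(U)$ together with a marking. There is a morphism $T\to T'$ if the underlying families agree and $T\supseteq T'$. Forgetting or repeating a wall or a level leaves a marking a marking. Thus $\Mark^r_{m,n}(U)$ has the same functoriality as $\Bord^r_{m,n}(U)$. We identify posets with their nerves.

\begin{proposition}\label{propcontractible}
The forgetful map $|\Mark^r_{m,n}|\to|\Bord^r_{m,n}|$ is a weak equivalence.
\end{proposition}

\begin{proof}
We first show that a single grid has a marking disjoint from any given finite collection of strands. In each closed component of each $\Sigma^a_{0m}$, choose a point off the walls and off the given strands. It lies in the interior of some $\Sigma^a_{j-1,j}$. If $a>0$ and $t_{a-1}<t_a$, the non-compactness condition provides a path through the interior of $W^{a-1,a}_{j-1,j}$ from this point to an interior point of $\Sigma^{a-1}_{j-1,j}$. We continue in this way down to the level $t_0$. We make the path smooth and transversal to the levels, prolong it slightly at both ends and orient it upwards. Since $W$ has dimension three, a small perturbation makes all these paths embedded, mutually disjoint and disjoint from the given strands. Any choice of normal vector fields yields the desired marking.

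By \ref{S} it suffices to show that, for a germ at $0\in\R^d$ of a family of grids, the poset $\mathcal{T}$ of germs of markings is contractible. Let $\mathcal{T}_0\subset\mathcal{T}$ be a finite, possibly empty, subposet. Choose a marking of the fiber over $0$ that is disjoint from all strands occurring in $\mathcal{T}_0$. Strands are compact, so this marking extends to nearby fibers. The defining conditions and the disjointness are open, so we obtain a germ $T_*\in\mathcal{T}$ that is disjoint from every $T\in\mathcal{T}_0$. In particular $\mathcal{T}\neq\emptyset$. The inclusions
\[ T\subseteq T\cup T_*\supseteq T_* \]
are natural in $T\in\mathcal{T}_0$ and show that $\mathcal{T}_0\to\mathcal{T}$ is null-homotopic. Every map from a sphere to the nerve of $\mathcal{T}$ factors through some $\mathcal{T}_0$, so $\mathcal{T}$ is contractible.
\end{proof}

\subsection{Construction of the field theory}\label{secconstruction}
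\begin{theorem}\label{thmtft}
For every modular category $\cC$ there is a symmetric monoidal functor of $(\infty,2)$-categories $\cZ:\Bord\to\Mor$ with the following properties.
\begin{enumerate}
\item $\cZ(\Sp^1)=A$. A surface $\Sigma$ without closed components is sent to the bimodule $V(\hS)$, placed in degree zero.
\item A closed connected surface of genus $g$ is sent to $\RHom_\cC(\F^{\otimes g},I)^*$.
\item On closed surfaces and non-compact bordisms between them, $H_0\cZ\cong V$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{A single marked grid.} Consider a grid with an anomaly datum and a marking $T$. Let $T^a_{ij}$ be the set of framed points in which the strands meet $\Sigma^a_{ij}$, and put
\[ M^a_{ij}=V(\hS^a_{ij};T^a_{ij})\ . \]
Strands miss the walls, so $M^a_{ii}$ is a tensor power of $A$ by \eqref{eqsphere}, with one factor for each circle of the $i$-th wall.

In simplicial degree $p$, label the parts of the strands lying in $\hW^{ab}_{ij}$ by $Q_p$, and put a coupon $\varepsilon$ at each end lying in the interior. Prolong the marked points vertically through $H^a_{ijl}$. The bordisms $\hW^{ab}_{ij}$ and $H^a_{ijl}$ are admissible because all their components meet the incoming boundary. The $B^a_i$ are admissible because $G$ is projective. Applying $V$ gives maps
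\[ M^a_{ij}\to M^b_{ij}\ ,\qquad M^a_{ij}\otimes M^a_{jl}\to M^a_{il}\ ,\qquad k\to M^a_{ii}\ . \]
They are simplicial, since coupons slide along strands and $\varepsilon$ absorbs the simplicial operators of $Q_\bullet$. The relations \ref{R1}--\ref{R3} remain valid in the presence of the strands, which stay away from the caps and handles. We thus obtain a chain $M^0\to\dots\to M^n$ of strictly associative and unital strings of simplicial vector spaces. Its maps are isomorphisms on the $M^a_{ii}$.

The strings $M^a$ are composite. It suffices to check \eqref{eqcomposite} in each simplicial degree. There its source is the iterated Hochschild complex of $A$ with coefficients in $V(\hS^a_{ij}\sqcup\hS^a_{jl})$, with one iteration for each circle of the $j$-th wall. Attach the corresponding handles one at a time. After each step, the component containing the new tube either still contains a cap, or it is a closed component of $\Sigma^a_{il}$ and hence contains a marked point. In both cases it has a projective label, so Proposition~\ref{propexcision} applies.

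\emph{Change of marking.} For $T\supseteq T'$, the deletion maps commute with the multiplications and units. They also commute with the maps $M^a_{ij}\to M^b_{ij}$. Indeed, the two composites differ only in how far a deleted strand runs into $\hW^{ab}_{ij}$ before it ends in $\varepsilon$, and such a strand can be retracted along itself. Each component of $\hS^a_{ij}$ contains a cap or meets $T'$. Hence the deletion maps are equivalences by Lemma~\ref{lemdeletion}.

Let $\mathsf{E}_{m,n}$ be the ordinary category whose objects are chains $M^0\to\dots\to M^n$ of strict composite strings of simplicial vector spaces, invertible on the diagonal entries. Its morphisms are the entrywise equivalences. We have constructed a functor from the poset of markings of a grid to $\mathsf{E}_{m,n}$.

\emph{Families.} In a marked family over $U$, the local identifications from Section~\ref{secmodels} can be chosen to preserve the strands, by isotopy extension. Since $V$ is isotopy invariant, the chains just constructed form a local system on $U$. As $U$ is contractible, taking global sections gives functors
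\[ \Mark^r_{m,n}(U)\longrightarrow(\mathsf{E}_{m,n})^r\ . \]
They commute with the simplicial operators in $m$ and $n$, which act on both sides by reindexing. They are pseudonatural in $U$ by restriction of sections, and pseudonatural in $r$ because $V$ is symmetric monoidal.

\emph{Descent.} Realization of simplicial vector spaces gives symmetric monoidal functors $\mathsf{E}_{m,n}\to\Mor_{m,n}$, natural in $(m,n)$. Their targets are spaces that do not depend on $U$. Passing to nerves and to the colimit over the extended simplices therefore yields maps
\begin{equation}\label{eqzigzag}
|\Bord^r_{m,n}|\xleftarrow{\ \simeq\ }|\Mark^r_{m,n}|\longrightarrow(\Mor_{m,n})^r\ ,
\end{equation}
coherently natural in $m$, $n$ and $r$. The left map is an equivalence by Proposition~\ref{propcontractible}. Inverting it gives a map of symmetric monoidal two-fold Segal spaces, and we define $\cZ$ as its completion.

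By \eqref{eqzigzag}, the values of $\cZ$ may be computed with any marking. The empty marking gives (1), and Lemma~\ref{lemdeletion} gives (2). Deleting all strands is natural and monoidal, and by the same lemma it induces an isomorphism on $H_0$. This gives (3).
\end{proof}

\begin{proposition}\label{propsharp}
The functor $\cZ$ extends to all bordisms if and only if $\cC$ is semisimple. If $\cC$ is not semisimple, there is no extension to the ball $\emptyset\to\Sp^2$, even at the level of homotopy categories.
\end{proposition}

\begin{proof}
If $\cC$ is semisimple, then $I$ is projective. Adding $I$-labeled unknots extends $V$ to all bordisms, and Lemma~\ref{lemdeletion} and Proposition~\ref{propexcision} hold without hypotheses on the labels. The above construction can then be carried out with no strands and without the non-compactness condition. Deleting all strands identifies $\cZ$ with the restriction of the result.

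Suppose that $\cC$ is not semisimple, and let $M:\Sp^2\sqcup\Sp^2\to\Sp^2$ be a ball with two smaller balls removed. By \ref{V2} and \ref{V3}, $V(\Sp^2)\cong k$ is spanned by a ball containing a closed admissible graph. The map $V(M)$ places two such graphs side by side. By \ref{V1} we may replace one of them by its evaluation. This is an endomorphism of $I$ that factors through a projective object, so it is zero. Hence $H_0\cZ(M)=0$. But filling one incoming sphere of $M$ with a ball gives the identity of $\Sp^2$. An extension to the ball would thus force the identity of $H_0\cZ(\Sp^2)\cong k$ to vanish.
\end{proof}

\begin{remark}\label{remnegron}
The complexes assigned to closed surfaces are bounded below and have finite-dimensional homology in each degree. Linear duality is symmetric monoidal on such complexes. Dualizing $\cZ$ and reading bordisms backwards therefore gives a symmetric monoidal functor on the $\infty$-category of unmarked bordisms whose components have non-empty \emph{outgoing} boundary. Its state spaces are $\RHom_\cC(\F^{\otimes g},I)$. This is the form in which the theory is conjectured in \cite{Neg26}. Like Negron's functor on the homotopy category, it recovers the theory of \cite{DGGPR22} in degree zero. We have not compared the maps that the two functors induce in higher degrees.
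\end{remark}

\section{Homotopy coherent action of the diffeomorphism group of the torus}\label{sectorus}
We now return to the Hochschild complex. We identify it with $\cZ(\T^2)$, compatibly with the cyclic symmetry, and then draw consequences for the ribbon twist.

\subsection{The action and Connes' cyclic symmetry}
Let $\Sigma$ be a closed surface with a Lagrangian. Weighted mapping cylinders form a central extension of its mapping class group by $\Z$. The pullback of this extension to $\Diff(\Sigma)$ acts on $\Sigma$ in $\Bord$, and hence on $\cZ(\Sigma)$. The central subgroup acts by scalars, by \ref{V1}. This is what we mean by a homotopy coherent \emph{projective} action of $\Diff(\Sigma)$. The extension splits uniquely over the identity component.

On $\T^2=\Sp^1\times\Sp^1$ we consider the curves $\alpha=\Sp^1\times\{1\}$ and $\beta=\{1\}\times\Sp^1$, and we use the Lagrangian spanned by $\beta$.

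\begin{theorem}\label{thmtorus}
There is an equivalence $CH(\cC)\simeq\cZ(\T^2)$, and hence a homotopy coherent projective action of $\Diff(\T^2)\simeq\T^2\rtimes\SL(2,\Z)$ on $CH(\cC)$, with the following properties.
\begin{enumerate}
\item The rotations along $\alpha$ act by Connes' circle action.
\item On $H_0$, the class $[f]$ of an endomorphism of a projective object $P$ corresponds to the solid torus $\Sp^1\times\D^2$ whose core has the product framing, the label $P$ and the coupon $f$.
\item The restriction to the stabilizer of a framed point, which is equivalent to $B_3$, is a strict projective action on the simplicial vector space $N(\F\otimes Q_\bullet)$. In degree $p$ it is dual to Lyubashenko's projective representation \cite{Lyu95} on $\cC(Q_p,\F)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal{K}$ be the topological category of oriented circles $C$ with a non-empty finite subset $S$. A morphism $(C,S)\to(C',S')$ is a diffeomorphism $\varphi$ with $\varphi(S)\supseteq S'$. The morphism spaces have contractible components, and $\mathcal{K}$ is equivalent to the opposite of the cyclic category without degeneracies. Forgetting $S$ gives a functor $q:\mathcal{K}\to B\Diff(\Sp^1)\simeq B\Sp^1$.

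The cyclic bar construction of $A$ is the functor $X(C,S)=A^{\otimes\pi_0(C\setminus S)}$ on $\mathcal{K}$. Its left Kan extension $q_!X$ is the Hochschild complex with Connes' action, see \cite[Chapter~7]{Lod98} and \cite[Appendix~B]{NS18}; as usual, degeneracies may be omitted. The underlying complex is computed as the colimit over the category $\Delta^\op_{\mathrm{inj}}$ of configurations $S$ avoiding a base point of the circle.

Let $\mathcal{J}$ be the analogous category of triples $(C,S,T)$, where $S$ and $T$ are disjoint, finite and non-empty. Let $\pi:\mathcal{J}\to\mathcal{K}$ forget $T$. Cut $C\times\Sp^1$ along $S\times\Sp^1$ and cap the pieces with disks labeled by $G$ and $G^\vee$. Call the resulting union of spheres $\Sigma_{C,S}$, and put
\[ Y(C,S,T)=V(\Sigma_{C,S};T\times\{1\})\ . \]
This is a functor on $\mathcal{J}$, where points of $S$ are removed by handle bordisms and points of $T$ by deletion.

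Deleting all of $T$ gives a map $Y\to\pi^*X$, by \eqref{eqsphere}. Attaching all handles gives a map $Y(C,S,T)\to V(C\times\Sp^1;T\times\{1\})$. The points $T\times\{1\}$, prolonged to short vertical strands, are a marking of the torus. By \eqref{eqzigzag}, the target of the last map is therefore the pullback along $q\pi$ of the local system $\cZ_\alpha:C\mapsto\cZ(C\times\Sp^1)$ on $B\Sp^1$. By adjunction we obtain maps of local systems
\begin{equation}\label{eqconnes}
q_!X\longleftarrow(q\pi)_!\,\pi^*X\longleftarrow(q\pi)_!\,Y\longrightarrow\cZ_\alpha\ .
\end{equation}
We claim that all three are equivalences.

The functor $\pi$ is a cocartesian fibration. Its fiber over $(C,S)$ is the category of non-empty finite configurations in the intervals $C\setminus S$, up to isotopy, with deletions as morphisms. Adding a new first point in a fixed interval gives a zigzag of natural transformations from the identity of this category to a constant functor. So the fibers are contractible and $\pi_!\pi^*X\simeq X$. This settles the first map. The second is an equivalence by Lemma~\ref{lemdeletion}.

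For the third, it suffices to consider the base point of $B\Sp^1$. Restrict $Y$ to the copy of $\Delta^\op_{\mathrm{inj}}$ in which $T$ is the base point of the circle. The colimit of this restriction is the Hochschild complex
\[ E=CH\big(A;V(\Sp^2;G,G^\vee,Q_\bullet)\big)\ , \]
and it maps to $(q\pi)_!Y$. The composite $E\to q_!X$ is an equivalence by Lemma~\ref{lemdeletion}. Hence $E\to(q\pi)_!Y$ is an equivalence. The composite $E\to\cZ_\alpha$ is an equivalence by Proposition~\ref{propexcision}. So the third map in \eqref{eqconnes} is an equivalence as well.

This proves (1). Statement (2) holds for $P=G$ by construction, and follows for general $P$ by writing $\id_P$ as a sum of morphisms through $G$. For (3), the framed point is a marking preserved by its stabilizer, so the action is the mapping class group action on $V(\T^2;Q_\bullet)$. By \cite[Theorem~1.1]{DGGPR23}, the dual of this projective representation is equivalent to Lyubashenko's in each degree.
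\end{proof}

\begin{remark}
The action can be made linear. Since $H^2(\SL(2,\Z);k^\times)=0$, the character by which the central subgroup $\Z$ acts extends to the central extension of $\SL(2,\Z)$. Twisting $V$ on marked tori by its inverse, and then forgetting the markings, gives an action of $\Diff(\T^2)$ itself. This does not change the action of the rotations.
\end{remark}

\subsection{The order of the twist and the exponent of a Hopf algebra}\label{sectwist}
In this subsection $k$ has characteristic zero. We identify $HH_0(A)$ with $V(\T^2)$ by Theorem~\ref{thmtorus}. For $\gamma\in\{\alpha,\beta\}$, consider the homotopy fixed points of the rotations along $\gamma$ on $CH(\cC)$. Let $U_\gamma\subseteq HH_0(A)$ be the image of their zeroth homology. An element $s\in\SL(2,\Z)$ with $s\beta=\alpha$ conjugates one circle of rotations into the other, so
\begin{equation}\label{eqconj}
s\,U_\beta=U_\alpha\ .
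\end{equation}
We denote the radical of $A$ by $J$, and we regard natural endomorphisms of $\id_\cC$ as elements of the center $Z(A)$.

\begin{lemma}\label{lemfixed}
\begin{enumerate}
\item The map $U_\alpha\to HH_0(A/J)$ is injective.
\item If $e\in Z(A)$ is an idempotent with $e\theta^n=e$ for some $n\ge1$, then $e\,HH_0(A)\subseteq U_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The homotopy fixed points of Connes' action compute negative cyclic homology \cite{Hoy15}. By Theorem~\ref{thmtorus}~(1), $U_\alpha$ is thus the image of $HC^-_0(A)$. Cyclic homology vanishes in negative degrees, so $HC_0^-(A)\cong HP_0(A)$ \cite[Section~5.1]{Lod98}. By Goodwillie's Theorem \cite{Goo85}, periodic cyclic homology in characteristic zero is unchanged by passing to the quotient by a nilpotent ideal. As $A/J$ is a product of matrix algebras, we get $HP_0(A)\cong HP_0(A/J)\cong HH_0(A/J)$. Hence the composite $HC^-_0(A)\to HH_0(A)\to HH_0(A/J)$ is bijective, which proves (1).

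(2) The circle is dualizable in $\Bord$. Its evaluation and coevaluation are products of an arc with $\Sp^1$, and they are invariant under rotations of $\Sp^1$. Its dimension is therefore the torus, equipped with the rotations along $\beta$. Symmetric monoidal functors preserve dimensions, naturally in the dualizable object. So the action of these rotations on $\cZ(\T^2)$ is the composite
\[ B\Sp^1\xrightarrow{\ \rho\ }\mathcal{M}_A\xrightarrow{\ \dim\ }\Dk\ . \]
Here $\mathcal{M}_A$ is the component of $A$ in the space of objects of $\Mor$, and $\rho$ describes the rotations of $\cZ(\Sp^1)=A$.

The loop space of $\mathcal{M}_A$ is the space of invertible $A$-bimodules in $\Dk$. Hence $\pi_2\mathcal{M}_A=Z(A)^\times$. The higher homotopy groups are negative Ext groups of the bimodule $A$ and vanish. Consequently $\rho$ lifts to a map
\[ K(\Z,2)\longrightarrow K(Z(A)^\times,2)\ , \]
which is determined by the image of the generator. This generator is the loop of annuli in which one boundary parametrization turns once. On $V(\Sp^2;G,G^\vee)\cong A$ it rotates one framed point, and so it acts by $\theta^{\pm1}$.

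The object $A$ of $\Mor$ is the direct sum of $eA$ and $(1-e)A$, and $K(Z(A)^\times,2)$ splits accordingly as a product. Since dimensions are additive, $CH(eA)$ is an equivariant direct summand of $\cZ(\T^2)$. The projection onto it inserts $e$ along a circle parallel to $\beta$, so its zeroth homology is $e\,HH_0(A)$. By hypothesis, the action on this summand factors through $K(\Z/n,2)$. This space is simply connected and rationally trivial, while the homotopy groups $\pi_j$, $j\ge2$, of the space of objects of $\Dk$ are $k$-vector spaces. By obstruction theory the action on $CH(eA)$ is trivial. Every class in $e\,HH_0(A)$ therefore lifts to the homotopy fixed points.
\end{proof}

The case $\sigma=I$ of the following theorem is the statement from the introduction. The general case is needed for Hopf algebras whose double is not ribbon.

\begin{theorem}\label{thmtwist}
Let $\cC$ be a non-semisimple modular category in characteristic zero. Then the rotations act non-trivially on $CH(\cC)$, so the action of $\Diff(\T^2)$ does not factor through the mapping class group. Moreover, let $\sigma\in\cC$ satisfy $\sigma\otimes\sigma\cong I$. Then $\theta$ has infinite order on the subcategory of objects whose double braiding with $\sigma$ is trivial.
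\end{theorem}

\begin{proof}
Let $\pi:P\to I$ be the projective cover. Choose $\eta:I\to P$ such that $\nu=\eta\pi$ has modified trace $1$. Since $I$ is not projective, $\pi\eta=0$ and hence $\nu^2=0$. The map $HH_0(A)\to HH_0(A/J)$ sends the class of an endomorphism of a projective object $P'$ to its traces on the spaces $\cC(P',L)$, with $L$ simple. It therefore kills the classes of nilpotent endomorphisms. Since $\mathsf{t}$ descends to $HH_0(A)$, Lemma~\ref{lemfixed}~(1) has the following consequence:
\begin{quote}
$(*)$ A linear combination of classes of nilpotent endomorphisms with non-zero modified trace does not lie in $U_\alpha$.
\end{quote}
In particular $[\nu]\notin U_\alpha$, which proves the first claim.

The double braiding of $\sigma$ with an object $X$ has the form $\id_\sigma\otimes z_X$, where $z\in Z(A)$ and $z^2=1$. The idempotent $e=(1+z)/2$ cuts out the subcategory in the statement. Put $d=\dim(\sigma)=\pm1$. For $\gamma\in\{\alpha,\beta\}$, let $L_\gamma$ be the endomorphism of $V(\T^2)$ given by the cylinder containing the curve $\gamma$, with the surface framing and the label $\sigma$. In the solid torus, $\beta$ encircles the core and $\alpha$ is parallel to it. Theorem~\ref{thmtorus}~(2) therefore gives
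\[ L_\beta[f]=d\,z\,[f]\ ,\qquad L_\alpha[f]=[\id_\sigma\otimes f]\ . \]
Moreover $sL_\beta s^{-1}=L_\alpha$, by functoriality of $V$.

Suppose that $e\theta^n=e$ for some $n\ge1$. By Lemma~\ref{lemfixed}~(2), the image of $1+dL_\beta=2e$ lies in $U_\beta$. By \eqref{eqconj}, the image of $1+dL_\alpha$ lies in $U_\alpha$. Thus $U_\alpha$ contains $[\nu]+d\,[\id_\sigma\otimes\nu]$. The modified trace of this element is $1+d^2=2$, contradicting $(*)$.
\end{proof}

The \emph{exponent} of a finite-dimensional Hopf algebra $H$ equals the order of $R_{21}R$, where $R$ is the $R$-matrix of the Drinfeld double $D(H)$ \cite[Theorem~2.5]{EG99}. For the standard facts on Hopf algebras used below, we refer to \cite{Rad12}.

\begin{corollary}\label{corexp}
A finite-dimensional Hopf algebra $H$ of finite exponent over a field of characteristic zero is semisimple.
\end{corollary}

\begin{proof}
We may extend scalars to the algebraic closure. Let $n$ be the exponent of $H$. The double $D(H)$ is factorizable and unimodular. Denote its Drinfeld element by $u$ and a non-zero integral by $\Lambda$. Adjoining a central element $v$ with $v^2=uS(u)$ gives a ribbon Hopf algebra $K=D(H)\oplus D(H)v$ with the same $R$-matrix and ribbon element $v$ \cite{RT90}. It is unimodular, since $\Lambda(1+v)$ is a two-sided integral.

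In a unimodular quasitriangular Hopf algebra, $uS(u)^{-1}$ is the distinguished grouplike element. In $K$ it has the grouplike square root $uv^{-1}$, which implements the square of the antipode. By the criterion of Kauffman and Radford \cite{KR93}, $D(K)$ is ribbon. Hence the category $\cC$ of finite-dimensional $D(K)$-modules is modular.

Let $\mathcal{B}$ be the category of finite-dimensional $K$-modules, so that $\cC$ is its Drinfeld center. Then $\cC$ contains $\mathcal{B}$ and $\mathcal{B}^{\mathrm{rev}}$ as tensor subcategories, and each is the centralizer of the other. Their intersection consists of the transparent objects of $\mathcal{B}$. As $D(H)$ is factorizable, these are the modules on which $D(H)$ acts trivially. They are the direct sums of $I$ and the one-dimensional module $\sigma$ on which $v$ acts by $-1$.

Let $\mathcal{E}\subseteq\cC$ be the tensor subcategory of subquotients of direct sums of objects $X\otimes Y$, with $X\in\mathcal{B}$ and $Y\in\mathcal{B}^{\mathrm{rev}}$. Its centralizer is $\mathcal{B}\cap\mathcal{B}^{\mathrm{rev}}$. A tensor subcategory of a non-degenerate braided finite tensor category equals its double centralizer \cite[Section~4]{Shi19}. So $\mathcal{E}$ is the centralizer of $\sigma$.

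On $\mathcal{B}$ and on $\mathcal{B}^{\mathrm{rev}}$, the $n$-th power of the double braiding is trivial. On each of them $\theta^n$ is therefore a monoidal automorphism of the identity. Such an automorphism is given by a grouplike element of $K$ and has finite order. Since $\theta_{X\otimes Y}=\theta_X\otimes\theta_Y$ for $X\in\mathcal{B}$ and $Y\in\mathcal{B}^{\mathrm{rev}}$, the twist has finite order on $\mathcal{E}$. By Theorem~\ref{thmtwist}, $D(K)$ is semisimple, and hence so is its Hopf subalgebra $H$.
\end{proof}

\end{document}
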